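\documentclass[11pt,oneside]{amsart}
\usepackage[hmargin=2.2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcor}[introtheorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathrm F}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Rips}{\operatorname{Rips}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Hom}{\operatorname{Hom}}
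\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Topological full groups with invariant measures]{Finiteness properties of topological full groups\\ with invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study topological full groups of free minimal subshifts which have comparison and carry an invariant probability measure. After a finite amplification, such a group is of type $\FP_n$ if and only if its homology is finitely generated up to degree $n$ and the sets of sites at which configurations differ are uniformly coarsely $(n-2)$-acyclic. For actions of $\Z^d$, this rules out type $\FP_{d+1}$. The bound is sharp: for every $d\geq 2$, we construct a minimal $\Z^d$-subshift whose topological full group has a simple commutator subgroup of type $\F_d$ but not of type $\FP_{d+1}$.
\end{abstract}

\maketitle

\section{Introduction}

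Topological full groups have two classical sources. One is Thompson's group $V$, which comes from the one-sided full shift. The other is the theory of minimal homeomorphisms of the Cantor set. Both produce infinite simple groups, but our knowledge of their finiteness properties is very uneven. Type $\F_n$ asks for a classifying space with finite $n$-skeleton, and type $\FP_n$ for a projective resolution of $\Z$ which is finitely generated up to degree $n$. For $n\geq2$, type $\F_n$ is the same as type $\FP_n$ together with finite presentability. Brown showed that $V$ is of type $\F_\infty$ \cite{Bro87}, and Matui extended this to irreducible shifts of finite type \cite{Mat15}. Using Garside categories, Li reached products of such shifts and large classes of higher rank graphs and self-similar actions \cite{Li21}. Related constructions give simple groups of type $\F_n$ which are not of type $\F_{n+1}$ \cite{SWZ,BZ}. All these arguments split a compact open set indefinitely into copies of finitely many model sets. An invariant probability measure makes that impossible.

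Much less is known when there is an invariant measure, as there is for every action of an amenable group. For a minimal $\Z$-subshift, the commutator subgroup of the full group is simple and finitely generated \cite{Mat06} and amenable \cite{JM}, but it is never finitely presented \cite{Mat06,GM}. Finite generation extends to $\Z^d$ and to expansive groupoids \cite{CJN,Nek19}, and homology can be computed in all degrees \cite{Li25}. Finite presentability was reached recently in \cite{OAI}, for a group of polygon exchanges coming from a $\Z^2$-action. As far as we know, no full group of a minimal Cantor system with an invariant measure was known to be of type $\FP_3$.

In this paper, we give a necessary and sufficient condition for type $\FP_n$ in this setting, and we use it to construct examples in every dimension. Let $\Lambda$ be an infinite group of type $\F_\infty$, let $X$ be a subshift over $\Lambda$, and put $\cG=\Lambda\ltimes X$. The \emph{difference set} of a subset $C\subseteq X$ is
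$$
D(C)=\{\lambda\in\Lambda: x(\lambda)\neq x'(\lambda)\text{ for some }x,x'\in C\}.
$$
We write $\Rips_r$ for the Rips complex at scale $r$ with respect to a left-invariant word metric, and consider the following condition.
\begin{enumerate}
\item[(D$_n$)] For every $r$ there is $r'$ such that $\tilde H_j(\Rips_rD(C))\to\tilde H_j(\Rips_{r'}D(C))$ is zero for all $j\leq n-2$ and all finite $C\subseteq X$ with at least two elements.
\end{enumerate}
Let $\mathcal R_m$ be the full equivalence relation on $m$ points. The group $\bF(\cG\times\mathcal R_m)$ is related to $\bF(\cG)$ as $\mathrm{GL}_m$ of a ring is related to its group of units.

\begin{introtheorem}\label{A}
Suppose that $\Lambda$ acts freely and minimally on the subshift $X$, with an invariant probability measure and with comparison (see \S\ref{s:regions}). For every $n\geq1$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\bF(\cG\times\mathcal R_m)$ is of type $\FP_n$ for infinitely many $m$.
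\item[(ii)] $\bF(\cG\times\mathcal R_m)$ is of type $\FP_n$ for all large $m$.
\item[(iii)] Condition (D$_n$) holds, and $H_j(\bF(\cG))$ is finitely generated for all $j\leq n$.
\end{enumerate}
In that case, the commutator subgroup of $\bF(\cG\times\mathcal R_m)$ is simple and of type $\FP_n$ for all large $m$.
\end{introtheorem}

By \cite{Li25}, the homological condition in (iii) holds as soon as the groupoid homology $H_j(\Lambda,C(X,\Z))$ is finitely generated for $j\leq n$. So the criterion can be checked on the dynamical system. Theorem~\ref{A} is proved in \S\ref{s:FP}. The main idea is to follow one tile at a time instead of entire partitions. Condition (D$_n$) says that the complex of tiles containing a given point is highly acyclic (\S\ref{s:tiles}). This forces the group to act trivially on the first obstruction to finiteness, and then ordinary homology detects that obstruction.

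For $\Lambda=\Z^d$, comparison is automatic, and $\cG\times\mathcal R_m$ is again the groupoid of a free minimal $\Z^d$-action. Here there is an upper bound.

\begin{introtheorem}\label{B}
Let $\cG$ be the groupoid of any free minimal action of $\Z^d$ on the Cantor set. For all large $m$, the group $\bF(\cG\times\mathcal R_m)$ is not of type $\FP_{d+1}$.
\end{introtheorem}

For example, the full groups in \cite{OAI} are not of type $\FP_3$ once the number of squares is large. Theorem~\ref{B} is proved in \S\ref{ss:Zd}. We do not know whether the amplification in Theorems~\ref{A} and \ref{B} can be dropped. It plays no role in the next result, which shows that the bound is attained.

\begin{introtheorem}\label{C}
For every $d\geq2$, there is a free minimal $\Z^d$-subshift whose topological full group and its infinite simple commutator subgroup are both of type $\F_d$ but not of type $\FP_{d+1}$.
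\end{introtheorem}

These are groups of piecewise translations of $d$-dimensional polytopes, see \S\ref{ss:poly} and \S\ref{ss:golden}. For finite presentability we follow the strategy which \cite{OAI} introduced for $d=2$: walls of large slope with small Galois conjugate propagate commutation relations, the kernel of a finitely presented cover is shown to be central, and $H_2$ finishes the argument. We give a complete proof in all dimensions, based on \S\ref{s:fp}. Without the walls of irrational slope, one meets the phenomenon discovered by Bestvina and Brady \cite{BB}.

\begin{introcor}\label{D}
For every $d\geq2$, there is a free minimal $\Z^d$-subshift whose topological full group has a simple commutator subgroup of type $\FP_d$ which is not finitely presented. For $d=2$, this simple group can be chosen to be amenable.
\end{introcor}

This is proved in \S\ref{ss:rational}. The amenability assertion is the only statement in this paper whose proof depends on \cite{OAI}. We make no claim about amenability for $d\geq3$.

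\section{Regions and their full groups}\label{s:regions}

Until the end of \S\ref{s:fp}, $\Lambda$ and $X$ are as in Theorem~\ref{A}, with $(\lambda x)(\nu)=x(\lambda^{-1}\nu)$. A \emph{region} is a non-empty compact open subset of $X\times\N$. The sets $X\times\{i\}$ are called \emph{layers}, and $X_m=X\times\{1,\dotsc,m\}$. We identify $X$ with $X_1$. An \emph{embedding} of one region into another is an injective map which is locally of the form $(x,i)\mapsto(\lambda x,j)$. The bijective embeddings $Y\to Y$ form a group $\Gamma(Y)$, with commutator subgroup $\Gamma'(Y)$. Thus $\Gamma(X_m)=\bF(\cG\times\mathcal R_m)$. If $U\subseteq Y$, then $\Gamma(U)\subseteq\Gamma(Y)$.

The letter $\mu$ stands for an invariant probability measure on $X$, copied to every layer. Inequalities involving $\mu$ are required for all such measures. \emph{Comparison} means that a region $U$ embeds into a region $V$ whenever $\mu(U)<\mu(V)$. A statement holds for all \emph{large} $Y$ if there is a constant $c$ such that it holds whenever $\mu(Y)\geq c$. For each $m$, every large region is isomorphic to one containing $X_m$.

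We write (H$_n$) for the condition that $H_j(\Gamma(X))$ is finitely generated for $j\leq n$.

\begin{theorem}[{\cite[Theorems A, B and F]{Li25}}]\label{t:Li}
Every inclusion of regions $U\subseteq Y$ induces an isomorphism $H_*(\Gamma(U))\cong H_*(\Gamma(Y))$. There is a connective spectrum $\mathbb K$ with $H_*(\mathbb K)\cong H_*(\Lambda,C(X,\Z))$ and $H_*(\Omega_0^\infty\mathbb K)\cong H_*(\Gamma(X))$.
\end{theorem}

By the Hurewicz theorem modulo finitely generated groups, (H$_n$) therefore holds if $H_j(\Lambda,C(X,\Z))$ is finitely generated for $j\leq n$.

Next we need complexes of disjoint embeddings, of the kind used for homological stability in \cite{SW,Li25}. Let $U$ be a region and $T\subseteq\Gamma(U)$ a subgroup, which is trivial unless stated otherwise. Let $\mathcal E(U,Y)$ be the flag complex whose vertices are the embeddings $U\to Y$ modulo precomposition by $T$. Two vertices are adjacent if their images are disjoint.

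\begin{lemma}\label{l:emb}
\begin{enumerate}
\item[(i)] If $3\mu(U)<\mu(Y)$, then $\Gamma(Y)$ acts transitively on the embeddings $U\to Y$.
\item[(ii)] Suppose that $\mu(U)\leq s$ and that $Y$ is large in terms of $s$ and $n$. Then $\mathcal E(U,Y)$ is $n$-connected, and $\Gamma(Y)$ acts transitively on its ordered $p$-simplices for $p\leq n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embeddings with disjoint images are exchanged by an involution. By comparison, any two embeddings are disjoint from a common third one. This gives (i) and the transitivity in (ii).

Connectivity follows by the usual common neighbour argument (compare \cite{Mes}). For large $Y$, any $2^{n+1}+n$ vertices have a common neighbour. Fix a vertex $v_0$ and a simplicial map $f$ from a sphere of dimension at most $n$. For each simplex $\xi$ of the sphere, in order of increasing dimension, choose a vertex $v_\xi$ adjacent to $v_0$, to the vertices of $f(\xi)$, and to $v_{\xi'}$ for all proper faces $\xi'$. Then $\xi\mapsto v_\xi$ maps the barycentric subdivision into the star of $v_0$. Together with $f$, it is simplicial on the standard triangulation of the cylinder between the sphere and its subdivision. So $f$ is null-homotopic.
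\end{proof}

\begin{lemma}\label{l:fg}
If $X_{18}\subseteq Y$, then $\Gamma'(Y)$ is infinite, simple and finitely generated. In particular, $\Gamma(Y)$ is finitely generated if (H$_1$) holds.
\end{lemma}

\begin{proof}
Let $\mathbf A\subseteq\Gamma'(Y)$ be the normal subgroup generated by the cyclic permutations of three disjoint copies of a region. It is infinite. It is simple and finitely generated by \cite[Theorems 1.1 and 1.2]{Nek19}, because the groupoid of $Y$ is minimal, effective and expansive. We show that $\Gamma(Y)/\mathbf A$ is abelian.

Let $g\in\Gamma(Y)$, and let $U$ be the part of $Y$ in one of the layers outside $X_6$. Choose disjoint copies $U_1,U_2$ of $U$ outside $U\cup gU$. The cycle $(U,U_1,U_2)$ followed by the cycle $(U_1,gU,U_2)$ agrees with $g$ on $U$. So $g\in\mathbf A\,\Gamma(Y\setminus U)$. Repeating this gives $\Gamma(Y)=\mathbf A\,\Gamma(X_6)$. Finally, $\Gamma(X_6)$ commutes with its conjugate by a suitable element of $\mathbf A$.
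\end{proof}

\section{Tile complexes}\label{s:tiles}

A \emph{window} is a finite subset $W\subseteq\Lambda$ with a marked element. The mark only serves to make the action of $\Lambda$ free. Let $\cW_r$ be the set of windows of diameter at most $r$, preordered by inclusion of the underlying sets. A $p$-simplex of its nerve is a chain $\mathbf W=(W_0\leq\dotsb\leq W_p)$. For $x\in X$, let $B_W(x)=\{x'\in X:x'|_W=x|_W\}$. These sets are the \emph{$W$-cylinders}.

For $C\subseteq X$, let $K^r(C)$ be the chain complex of the nerve of $\cW_r$, modulo the chains with $W_0\cap D(C)\neq\emptyset$. If $x\in C$, the surviving chains are those with $C\subseteq B_{W_0}(x)$. The retraction $W\mapsto W\cap D(C)$ shows that
$$
H_*(K^r(C))=H_*(\Rips_r\Lambda,\Rips_rD(C)).
$$
As $\Lambda$ is of type $\F_\infty$, each $\tilde H_j(\Rips_r\Lambda)$ dies at some larger scale \cite{Bro87}. By the long exact sequence, (D$_n$) is therefore equivalent to the following statement:
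\begin{equation}\label{e:D}
\text{for every $r$ there is $r'$ such that $H_j(K^r(C))\to H_j(K^{r'}(C))$ is zero for $j\leq n-1$,}
\end{equation}
where $r'$ does not depend on the finite set $C$ with $\#C\geq2$. The same $r'$ then works for infinite $C$, because $D(C)$ is the directed union of the difference sets of the finite subsets of $C$.

For a region $Y$, put $R(Y)=C(Y,\Z)\rtimes\Gamma(Y)$. Given a subgroup $H\subseteq\Gamma(Y)$ and an $H$-invariant clopen set $U\subseteq Y$, form the $R(Y)$-module
$$
N(H,U)=R(Y)1_U\otimes_{\Z H}\Z=\bigoplus_{gH}C(gU,\Z).
$$
For instance, $N(\Gamma(Y),Y)=C(Y,\Z)$. Tensoring $R(Y)1_U$ with a free $\Z H$-resolution of $\Z$ gives a projective resolution of $N(H,U)$. Hence $N(H,U)$ is of type $\FP_k$ if $H$ is, and
\begin{equation}\label{e:Shapiro}
\Ext^*_{R(Y)}(N(H,U),-)=H^*(H,1_U\,\cdot-).
\end{equation}

\begin{definition}
A \emph{$p$-tile} of scale $r$ in $Y$ is a triple $(\mathbf W,B,\sigma)$, where $\mathbf W$ is a $p$-simplex of the nerve of $\cW_r$, $B$ is a $W_0$-cylinder and $\sigma:B\to Y$ is an embedding. We identify it with $(\lambda\mathbf W,\lambda B,\sigma\lambda^{-1})$ for all $\lambda\in\Lambda$. The \emph{tile complex} has terms
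$$
P^r_p(Y)=\bigoplus_{(\mathbf W,B,\sigma)}C(\sigma B,\Z).
$$
For $j\geq1$, the face map $d_j$ omits $W_j$. The map $d_0$ omits $W_0$ and sends a function to the sum of its restrictions to the sets $\sigma B'$, placed in the summands for $(B',\sigma|_{B'})$, where $B'\subseteq B$ runs through the $W_1$-cylinders. Summation defines an augmentation $P^r_0(Y)\to C(Y,\Z)$.
\end{definition}

This is a complex of $R(Y)$-modules, and $\tilde H_*$ will denote the homology of the augmented complex. Suppose that $\mu(Y)>3$. By Lemma~\ref{l:emb}(i), each $P^r_p(Y)$ is then a finite direct sum of modules $N(\Gamma(Y\setminus U),U)$ with $\mu(U)\leq1$.

Modules over $C(Y,\Z)$ are sheaves on $Y$. Taking stalks is exact, and a map is zero if it is zero on all stalks. Let $y=(x,i)\in Y$. As the action is free, every tile whose image contains $y$ has a unique representative with $x\in B$ and $\sigma(x)=y$. So the stalk $P^r_p(Y)_y$ is the free abelian group on the pairs
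$$
(\mathbf W,\sigma),\qquad \sigma:B_{W_0}(x)\to Y,\quad\sigma(x)=y.
$$
By freeness again, all these embeddings agree near $x$.

The next proposition is the key to Theorem~\ref{A}. The decomposition in its proof resembles Davis's formula for the homology of a space with a reflection group action \cite{Dav}.

\begin{proposition}\label{p:acyclic}
Assume (D$_n$). For every $r$ there is $r'$ with the following property. If $Y^+$ is obtained from a region $Y$ by adding a new layer, then
$\tilde H_j(P^r(Y)_y)\to\tilde H_j(P^{r'}(Y^+)_y)$
is zero for all $y\in Y$ and $j\leq n-1$.
\end{proposition}

\begin{proof}
Let $y=(x,i)$, and let $\mathcal N$ be the monoid of clopen neighbourhoods of $x$ in $X$ under intersection. The filters in $\mathcal N$ correspond to the closed sets $C\subseteq X$ containing $x$. The monoid ring $\Z[\mathcal N]$ is the ring of locally constant functions on the compact space of these sets, with $V\in\mathcal N$ corresponding to the indicator function of $\{C:C\subseteq V\}$.

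Let $\mathcal L$ be the free abelian group on all embeddings $\theta:V\to Y$ with $V\in\mathcal N$ and $\theta(x)=y$. It is a $\Z[\mathcal N]$-module by restriction. Each stalk $\mathcal L_C$ is a direct limit of summands of $\mathcal L$, hence torsion-free. Moreover, $\mathcal L_{\{x\}}=\Z$. Define a complex of $\Z[\mathcal N]$-modules by
$$
E^r_p=\bigoplus_{\mathbf W}B_{W_0}(x)\cdot\mathcal L,
$$
where $d_0$ multiplies by $B_{W_1}(x)$, and augment it by $\mathcal L\to\mathcal L_{\{x\}}=\Z$. Its stalk at $C\neq\{x\}$ is $K^r(C)\otimes\mathcal L_C$. Its stalk at $\{x\}$ is the augmented chain complex of the nerve of $\cW_r$. By \eqref{e:D}, there is $r'$ such that $\tilde H_j(E^r)\to\tilde H_j(E^{r'})$ vanishes on all stalks for $j\leq n-1$. So this map is zero.

A basis of $E^r_p$ consists of the pairs $(\mathbf W,\theta)$ such that the domain of $\theta$ lies in $B_{W_0}(x)$. Thus $P^r(Y)_y\subseteq E^r$. We also have a chain map $E^{r'}\to P^{r'}(Y^+)_y$, which extends $\theta$ to $B_{W_0}(x)$ by sending each remaining point to its copy in the new layer. The map in the proposition is induced by the composite
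$P^r(Y)_y\to E^r\to E^{r'}\to P^{r'}(Y^+)_y$.
\end{proof}

There is a converse, for which no new layer is needed.

\begin{lemma}\label{l:detect}
Let $X_2\subseteq Y$. If $\tilde H_j(P^r(Y))\to\tilde H_j(P^{r'}(Y))$ is zero, then so is $H_j(K^r(C))\to H_j(K^{r'}(C))$ for every finite $C\subseteq X$ with $\#C\geq2$.
\end{lemma}

\begin{proof}
Write $C=\{x,x_1,\dotsc,x_s\}$ and $y=(x,1)$. Let $z=\sum c_{\mathbf W}\mathbf W$ represent a $j$-cycle of $K^r(C)$. Choose disjoint clopen neighbourhoods $e_\nu$ of the points $x_\nu$ which do not contain $x$. Take them so small that each is contained in or disjoint from $B_W(x)$, for every window $W$ occurring in $z$. For $I\subseteq\{1,\dotsc,s\}$, let $\sigma_I:X\to Y$ send $\bigcup_{\nu\in I}e_\nu$ to the second layer and the rest of $X$ to the first. Put
$$
\hat z=\sum_{\mathbf W}c_{\mathbf W}\sum_I(-1)^{\#I}\,(\mathbf W,\sigma_I|_{B_{W_0}(x)}).
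$$
The inner sum vanishes if $C\not\subseteq B_{W_0}(x)$, and the same holds for the faces of the chains $\mathbf W$. So $\hat z$ is a cycle in the augmented complex $P^r(Y)_y$, and it bounds in $P^{r'}(Y)_y$. Now send $(\mathbf W,\sigma)$ to $\mathbf W$ if $C\subseteq B_{W_0}(x)$ and $\sigma(x_\nu)=(x_\nu,1)$ for all $\nu$, and to zero otherwise. This is a chain map $P^{r'}(Y)_y\to K^{r'}(C)$, and it takes $\hat z$ to $z$.
\end{proof}

\section{Finiteness properties of topological full groups}\label{s:FP}

\subsection{The strategy}

A \emph{null system} is a direct system of modules $M=(M_i)$ with direct limit zero. For a module $N$ over a ring $R$ and for a group $H$, we write
$$
e^j_R(N,M)=\varinjlim\Ext^j_R(N,M_i),\qquad h^j(H,M)=\varinjlim H^j(H,M_i).
$$
By the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bie}, $N$ is of type $\FP_k$ if and only if $e^j_R(N,M)=0$ for all $j\leq k$ and all null systems $M$. We proceed by induction on $k$, so our task is to show that classes in $h^{k+1}$ vanish.

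Let $H$ be of type $\FP_k$, where $k\geq1$. Choose a free resolution $F$ of $\Z$ which is finitely generated up to degree $k$, and put $\Omega=\ker(F_k\to F_{k-1})$. Since $\varinjlim\Hom_H(F_k,M_i)=0$, we have
$$
h^{k+1}(H,M)=\varinjlim\Hom_H(\Omega,M_i).
$$
Thus a class $\omega\in h^{k+1}(H,M)$ has images $Z_i(\omega)\subseteq M_i$. They are well defined \emph{eventually}, that is, for large $i$. A morphism of null systems annihilates $\omega$ if and only if it eventually annihilates $Z_i(\omega)$.

\begin{lemma}\label{l:image}
Let $H$ be of type $\FP_k$ and $\omega\in h^{k+1}(H,M)$.
\begin{enumerate}
\item[(i)] Suppose that $M$ and $\omega$ are restricted from a larger group $G$. Then every finitely generated subgroup of $G$ which centralizes $H$ eventually fixes $Z_i(\omega)$ pointwise.
\item[(ii)] If $H$ eventually fixes $Z_i(\omega)$ pointwise and $H_{k+1}(H)$ is finitely generated, then $\omega=0$.
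\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $c\in G$ centralizes $H$, then $c-1$ is an $H$-linear endomorphism of $M$. It annihilates $\omega$, because inner automorphisms act trivially on the cohomology of $G$. Apply this to finitely many generators.

(ii) The map $\Omega\to M_i$ factors through the coinvariants $\Omega_H$. These are finitely generated by the exact sequence $0\to H_{k+1}(H)\to\Omega_H\to(F_k)_H$. So the map is eventually zero.
\end{proof}

\begin{lemma}\label{l:descent}
Let $P\to N$ be an augmented complex of $R$-modules such that $P_1,\dotsc,P_{k+1}$ are of type $\FP_k$. Let $R_0\subseteq R$ be a unital subring and $\iota:N_0\to N$ an $R_0$-linear map. Suppose that $\iota$ is covered, in degrees at most $k+1$, by a chain map from a projective resolution $F$ of $N_0$ to $P$. If $\omega\in e^{k+1}_R(N,M)$ pulls back to zero in $e^{k+1}_R(P_0,M)$, then it pulls back to zero in $e^{k+1}_{R_0}(N_0,M)$.
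\end{lemma}

\begin{proof}
Discard the terms of $P$ and $F$ in degrees above $k+1$. In the spectral sequence $e^q_R(P_p,M)\Rightarrow e^{p+q}_R(P,M)$, the only term of total degree $k+1$ which can be non-zero has $p=0$. So $\omega$ pulls back to zero in $e^{k+1}_R(P,M)$, and hence in $e^{k+1}_{R_0}(F,M)$. The group $e^{k+1}_{R_0}(N_0,M)$ embeds into the latter.
\end{proof}

\subsection{Establishing finiteness properties}

\begin{lemma}\label{l:stab}
Suppose that $\Gamma(Y)$ is of type $\FP_k$ for all large $Y$. If $m$ is large, then the restriction map
$h^{k+1}(\Gamma(Y),M)\to h^{k+1}(\Gamma(X_m),M)$
is injective for every region $Y\supseteq X_m$ and every null system $M$.
\end{lemma}

\begin{proof}
Let $U$ be the part of $Y$ in one of the layers outside $X_m$. By Lemma~\ref{l:emb}, the complex $\mathcal E(U,Y)$ is $k$-connected and has one orbit of $p$-simplices for each $p\leq k+1$. Each stabilizer is the product of a finite group and the full group of a large region, so it is of type $\FP_k$. The stabilizer of the inclusion $U\to Y$ is $\Gamma(Y\setminus U)$. Apply Lemma~\ref{l:descent} to the chain complex of $\mathcal E(U,Y)$, with $R_0=R=\Z\Gamma(Y)$ and $N_0=N=\Z$. It shows that restriction to $\Gamma(Y\setminus U)$ is injective. Now remove the other layers outside $X_m$ in the same way.
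\end{proof}

\begin{proposition}\label{p:step}
Let $k\geq1$, and assume (D$_{k+1}$) and (H$_{k+1}$). If $\Gamma(Y)$ is of type $\FP_k$ for all large $Y$, then it is of type $\FP_{k+1}$ for all large $Y$.
\end{proposition}

\begin{proof}
Fix a large $m$. Put $Y_0=X_m$ and $Y_1=X_{m+k+1}$, and let $Y_2$ consist of the next $m$ layers. We may assume that $Y\supseteq Y_1\sqcup Y_2$. Let $M$ be a null system and $\omega\in h^{k+1}(\Gamma(Y),M)$. By Lemma~\ref{l:stab}, it suffices to show that the restriction $\omega_0$ of $\omega$ to $\Gamma(Y_0)$ is zero.

For $y\in Y_1$, let $M_i^y$ consist of the elements of $M_i$ which are fixed by $\Gamma(e\sqcup Y_2)$ for some clopen neighbourhood $e\subseteq Y_1$ of $y$. We have $gM_i^y=M_i^{gy}$ for $g\in\Gamma(Y_1)$. Hence the quotients
$$
\bar M_i=C(Y_1,M_i)\big/\{f: f(y)\in M_i^y\text{ for all }y\in Y_1\}
$$
form a null system of modules over $R=R(Y_1)$. Mapping $M_i$ to the constant functions, we obtain from $\omega$ a class
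$$
\bar\omega\in h^{k+1}(\Gamma(Y_1),\bar M)=e^{k+1}_R(C(Y_1,\Z),\bar M).
$$

We claim that $\bar\omega$ pulls back to zero on $P_0^r(Y_1)$ for every $r$. Consider a summand $N(H,U)$, where $H=\Gamma(Y_1\setminus U)$. This group is of type $\FP_k$. By \eqref{e:Shapiro}, the pullback is the image of $\omega|_H$ under the map $M\to1_U\bar M$, $z\mapsto1_Uz$. The group $\Gamma(U\sqcup Y_2)$ is finitely generated and centralizes $H$. By Lemma~\ref{l:image}(i), we eventually have $Z_i(\omega|_H)\subseteq M_i^y$ for all $y\in U$. This proves the claim.

Now put $R_0=C(Y_1,\Z)\rtimes\Gamma(Y_0)$ and $N_0=C(Y_0,\Z)$. Let $F$ be a projective resolution of $N_0$ over $R_0$ on which $1_{Y_0}$ acts as the identity. The augmentation of $1_{Y_0}P^0(Y_0)$ is onto $N_0$. Applying Proposition~\ref{p:acyclic} in degrees $j=0,\dotsc,k$, and adding one layer each time, we obtain an $r$ and a chain map $F\to P^r(Y_1)$ in degrees at most $k+1$ which covers the inclusion $N_0\to C(Y_1,\Z)$. The modules $P^r_p(Y_1)$ are of type $\FP_k$. So Lemma~\ref{l:descent} shows that $\omega_0$ is annihilated by the map $M\to1_{Y_0}\bar M$. In other words, we eventually have
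$$
Z_i(\omega_0)\subseteq M_i^y\qquad\text{for all }y\in Y_0.
$$

Let $u$ be the involution which exchanges $Y_0$ and $Y_2$ layer by layer. Take $z\in Z_i(\omega_0)$. By compactness, there is a finite partition of $Y_0$ into clopen sets $e$ such that each $\Gamma(e\sqcup Y_2)$ fixes $z$. The involution $u$ is a product of elements of these groups, so it fixes $z$. By Lemma~\ref{l:image}(i), the group $\Gamma(Y_2)$ also eventually fixes $Z_i(\omega_0)$ pointwise. Hence so does $u\Gamma(Y_2)u=\Gamma(Y_0)$. Lemma~\ref{l:image}(ii) and Theorem~\ref{t:Li} now give $\omega_0=0$.
\end{proof}

\subsection{Necessity of the connectivity condition}

\begin{proposition}\label{p:converse}
Let $k\geq0$ and $X_4\subseteq Y$. Suppose that $\Gamma(Y)$ is of type $\FP_{k+1}$, and that $\Gamma(Y\setminus U)$ is of type $\FP_k$ whenever $\mu(U)\leq1$. Then (D$_{k+1}$) holds.
\end{proposition}

\begin{proof}
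The complex $P^\infty=\bigcup_rP^r(Y)$ is a resolution of $C(Y,\Z)$. Indeed, its stalk at $y=(x,i)$ computes the derived colimits of a functor on the directed set of all windows. These vanish in positive degrees. The colimit itself is $\Z$, since the cylinders $B_W(x)$ shrink to $x$.

Choose a projective resolution $F$ of $C(Y,\Z)$ over $R(Y)$ which is finitely generated up to degree $k+1$, and a chain map $\phi:F\to P^\infty$ over the identity. Fix $r$. The terms of $P^r(Y)$ are of type $\FP_k$, so there is a quasi-isomorphism $\varepsilon:\tilde P\to P^r(Y)$ from a complex of projective modules which is finitely generated up to degree $k$ (see \cite[\S1]{Bro87}). Choose $\psi:\tilde P\to F$ compatible with the augmentations. Then $\varepsilon$ and $\phi\psi$ are homotopic as maps to $P^\infty$. Some $P^{r'}(Y)$ contains $\phi(F_j)$ for $j\leq k+1$ and the image of $\tilde P_j$ under the homotopy for $j\leq k$. As $F$ is a resolution, the map $\tilde H_j(P^r(Y))\to\tilde H_j(P^{r'}(Y))$ is zero for $j\leq k$. Lemma~\ref{l:detect} gives \eqref{e:D} with $n=k+1$.
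\end{proof}

\subsection{Commutator subgroups}

\begin{proposition}\label{p:derived}
Let $n\geq1$. If $\Gamma(X_m)$ is of type $\FP_n$ for all large $m$, then so is $\Gamma'(X_m)$. The same holds for type $\F_n$.
\end{proposition}

\begin{proof}
Choose $g_1,\dotsc,g_s\in\Gamma(X)$ whose classes generate $H_1(\Gamma(X))$, and let $g_\nu$ act on the $\nu$-th layer. This gives a finitely generated abelian group $T\subseteq\Gamma(X_s)$. By Theorem~\ref{t:Li}, it maps onto $H=H_1(\Gamma(X_m))$.

Consider $\mathcal E(X_s,X_m)$, formed with this $T$, for large $m$. For $p\leq n$, the pointwise stabilizer of a $p$-simplex in $\Gamma(X_m)$ is conjugate to $T^{p+1}\times\Gamma(X_{m-(p+1)s})$. It maps onto $H$, so $\Gamma'(X_m)$ is transitive on $p$-simplices. The kernel of this map to $H$ projects onto $\Gamma(X_{m-(p+1)s})$, with finitely generated abelian kernel. Thus $\Gamma'(X_m)$ acts cocompactly on the $(n-1)$-connected $n$-skeleton, with stabilizers of type $\FP_n$, respectively $\F_n$. Brown's criterion \cite{Bro87} applies.
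\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Assume (iii). By Lemma~\ref{l:fg} and Proposition~\ref{p:step}, $\Gamma(Y)$ is of type $\FP_n$ for all large $Y$. This implies (ii), and (ii) implies (i).

We show by induction on $n$ that (i) implies (iii). Condition (H$_n$) follows from Theorem~\ref{t:Li}. By the induction hypothesis and the previous paragraph, $\Gamma(Y)$ is of type $\FP_{n-1}$ for all large $Y$; for $n=1$ this is vacuous. So Proposition~\ref{p:converse} applies to $Y=X_m$ for a suitable large $m$, and it gives (D$_n$).

The last assertion follows from Lemma~\ref{l:fg} and Proposition~\ref{p:derived}.
\end{proof}

\section{Finite presentations}\label{s:fp}

In this section, we reduce finite presentability to a statement about the Boolean algebra of clopen sets.

\subsection{Lifts of clopen sets}

Assume (H$_1$), fix $m\geq18$, and put $\Gamma=\Gamma(X_m)$ and $[m]=\{1,\dotsc,m\}$. For $I\subseteq[m]$, write $\Gamma_I=\Gamma(X\times I)$. Let $A$ be the universal central extension of $\Alt(m)$, so that $H_1(A)=H_2(A)=0$. For $\#I\geq5$, let $A_I$ be the commutator subgroup of the preimage of $\Alt(I)$. It is a perfect central extension of $\Alt(I)$, so no proper subgroup of it maps onto $\Alt(I)$. For $a\in A$ and a clopen set $U\subseteq X$, let $a_U\in\Gamma$ permute the layers by $a$ over $U$ and fix all other points.

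Fix a finite Boolean algebra $\mathcal A_0$ of clopen subsets of $X$. Choose finite symmetric sets $\Sigma_I\subseteq\Gamma_I$, increasing with $I$, such that $\Sigma_I$ generates $\Gamma_I$ whenever that group is finitely generated. We also require that $\Sigma_{\{i\}}$ contains generators of $\Lambda$ acting on the $i$-th layer, and that $\Sigma_I$ contains $a_U$ for $a\in A_I$ and $U\in\mathcal A_0$. Let $G$ be the group with generators $\Sigma_{[m]}$ and all relations of length at most $L$ which hold in $\Gamma$. Let $\pi:G\to\Gamma$ be the projection, $K$ its kernel, and $G_I=\langle\Sigma_I\rangle\subseteq G$. By increasing $L$, we can kill any finitely many elements of $K$. In particular, we may assume the following.
\begin{itemize}
\item $G_I$ and $G_J$ commute if $I\cap J=\emptyset$.
\item The action of $\Lambda$ on the $i$-th layer lifts to a homomorphism $\delta_i:\Lambda\to G_{\{i\}}$. We put $\delta_I=\prod_{i\in I}\delta_i$ and $\delta=\delta_{[m]}$.
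\item The map $a\mapsto a_X$ lifts to a homomorphism $\one:A\to G$ which commutes with $\delta$ and satisfies $\one(A_I)\subseteq G_I$.
\end{itemize}

\begin{definition}
A \emph{lift} of a clopen set $U\subseteq X$ is a homomorphism $p:A\to G$ with
$$
\pi p(a)=a_U,\qquad\one(a)p(b)\one(a)^{-1}=p(aba^{-1}),\qquad p(A_I)\subseteq G_I
$$
for all $a,b\in A$ and $\#I\geq5$.
\end{definition}

For large $L$, every set in $\mathcal A_0$ has a lift. Conjugation by $\delta$ defines an action of $\Lambda$ on lifts. The trivial homomorphism is a lift of $\emptyset$, denoted by $0$. If $p$ is a lift of $U$, then $p^c(a)=\one(a)p(a)^{-1}$ commutes with $p(A)$ and defines a lift of $X\setminus U$.

We write $p\perp q$ if $p(A)$ and $q(A)$ commute. In that case, the pointwise product is a lift, denoted by $p+q$. We write $p\leq h$ if $p\perp h^c$. Equivalently, $h(a)p(b)h(a)^{-1}=p(aba^{-1})$ for all $a,b$. Then $h=p+(h-p)$, where $h-p=(p+h^c)^c$. We call $p$ and $h$ \emph{compatible} if $p=p_1+p_2$ with $p_1\leq h$ and $p_2\leq h^c$, and we then write $p\wedge h=p_1$. All these notions are preserved when $L$ increases.

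\begin{lemma}\label{l:calc}
\begin{enumerate}
\item[(i)] If $p\leq h$ and $q\leq h^c$, then $p\perp q$. In particular, $\leq$ is transitive.
\item[(ii)] Compatibility is symmetric, and $p\wedge h$ is well defined. The lifts compatible with $h$ are closed under complements, sums and meets, when these are defined. Pairwise compatible lifts generate a Boolean algebra.
\item[(iii)] Let $\one=\sum_\nu h_\nu$, with each $h_\nu$ compatible with $p$ and $q$. If $p\wedge h_\nu$ and $q\wedge h_\nu$ are compatible for all $\nu$, then so are $p$ and $q$. The same holds for $\perp$.
\item[(iv)] Let $q\leq h$, and let $p,p'$ be compatible with $h$ and satisfy $p\wedge h=p'\wedge h$. Then $q$ is compatible with $p$ if and only if it is compatible with $p'$, and in that case $q\wedge p=q\wedge p'$.
\item[(v)] After increasing $L$, any given finitely many lifts are pairwise compatible and satisfy all Boolean relations which hold between the underlying sets.
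\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\#I=\#J=6$ and $I\cap J=\{i\}$. The group $p(A_I)$ is generated by the conjugates of $p(A_{I\setminus i})$ under $h(A_I)$. Likewise, $q(A_J)$ is generated by the conjugates of $q(A_{J\setminus i})$ under $h^c(A_J)$. Each of $p(A_{I\setminus i})$ and $h(A_I)$ commutes with each of $q(A_{J\setminus i})$ and $h^c(A_J)$: three of these pairs lie on disjoint sets of layers, and $h\perp h^c$. So $p(A_I)$ commutes with $q(A_J)$. For fixed $J$, these groups $A_I$ generate $A$. The groups $A_J$ generate $A$ as well.

(ii) If $p=p_1+p_2$ as above, then $h=p_1+(h-p_1)$, and $h-p_1\leq p^c$ by (i). This gives symmetry. The identity
\begin{equation}\label{e:meet}
p_1([a,b])=[h(a),p(b)]
\end{equation}
determines $p_1$, and shows that its image lies in $\langle p(A),h(A)\rangle$.

Let $G^h$ be generated by the images of all lifts below $h$. By (i), it commutes with $G^{h^c}$. We claim that $p$ is compatible with $h$ if and only if $p(A)\subseteq G^hG^{h^c}$. One direction is clear. For the other, the product map $G^h\times G^{h^c}\to G^hG^{h^c}$ is a central extension. Since $H_1(A)=H_2(A)=0$, the map $p$ lifts uniquely to a homomorphism $(p_1,p_2)$. By uniqueness, $p_1$ and $p_2$ are equivariant for conjugation by $\one(A)$. They have the correct projections to $\Gamma$, and they commute with $h^c$ and $h$, respectively. So \eqref{e:meet} holds. It gives $p_1(A_I)\subseteq G_I$, and hence $p_2(A_I)\subseteq G_I$. This proves the claim.

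The closure properties follow from the claim and \eqref{e:meet}. Given finitely many pairwise compatible lifts, we can therefore split $\one$ successively along each of them. The resulting meets are pairwise orthogonal by (i), and each given lift is a sum of some of them.

(iii) By (i), $p\wedge h_\nu\perp q\wedge h_{\nu'}$ for $\nu\neq\nu'$. Now use (ii) and the decompositions $p=\sum p\wedge h_\nu$ and $q=\sum q\wedge h_\nu$.

(iv) As $q\perp p\wedge h^c$, part (ii) shows that $q$ is compatible with $p$ if and only if it is compatible with $p\wedge h$. In that case $q\wedge p=q\wedge(p\wedge h)$.

(v) The given lifts and $\one$ generate a subgroup $H$ with $\pi(H)$ finite. So $H\cap K$ is finitely generated, and we can kill it. Then $\pi$ is injective on $H$. The required meets are given by \eqref{e:meet}, and all identities between them can be checked in $\Gamma$.
\end{proof}

\subsection{A criterion}

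\begin{definition}
Condition (L) holds for $m$ if, for some choice of $G$ as above, there is a $\Lambda$-equivariant map $U\mapsto\widehat U$ which assigns a lift to every clopen set, takes disjoint unions to sums, and satisfies $\widehat X=\one$.
\end{definition}

\begin{theorem}\label{t:fp}
Assume (H$_2$). If $m$ is large and (L) holds for $m$, then $\Gamma(X_m)$ is finitely presented.
\end{theorem}

\begin{proof}
For large $s$, the group $\Gamma(X_{s+1})$ is transitive on the oriented edges of the connected complex $\mathcal E(X,X_{s+1})$. So it is generated by $\Gamma(X_s)$ and a $3$-cycle of layers. Fix $s\geq18$ from which on this holds, and let $m$ be large in terms of $s$. Write $[m]=I\sqcup J$ with $\#J=s$. Then $\Gamma$ is generated by $\Gamma_J$ and the elements $a_X$. After increasing $L$, the group $G$ is generated by $G_J$ and $\one(A)$.

The group $\Gamma$ acts on the simply connected complex $\mathcal E(X_s,X_m)$ with cocompact $2$-skeleton. It is transitive on vertices, with stabilizer $\Gamma_I$, and the edge stabilizers are finitely generated. By \cite{Bro84}, $\Gamma$ is obtained from $\Gamma_I$ by adding finitely many generators and relations. After increasing $L$, it follows that $K$ is the normal closure of $K\cap G_I$. We will show that $K\cap G_I$ is central in $G$.

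For $i\in I$ and a non-empty clopen set $e\subseteq X$, put $E(e,i)=\widehat e(A_{J\cup\{i\}})$. Let $g\in\Sigma_I$. Partition $X\times I$ into finitely many sets $U\times\{i\}$ on which $g$ has the form $(x,i)\mapsto(\lambda x,i')$. We claim that, for large $L$,
\begin{equation}\label{e:transport}
\delta_J(\lambda)g\text{ conjugates }E(e,i)\text{ to }E(\lambda e,i')\quad\text{for all }e\subseteq U.
\end{equation}
For $e=U$, this holds in $\Gamma$ and amounts to finitely many relations, which we impose. For general $e$, the element $\delta_J(\lambda)g$ acts on $G_J$ as $\delta(\lambda)$ does. So it conjugates $\widehat e(A_J)$ to $\widehat{\lambda e}(A_J)$. Since $E(e,i)$ is generated by the conjugates of $\widehat e(A_J)$ under $E(U,i)$, the claim follows.

Now let $z\in K\cap G_I$ and $(x,i)\in X\times I$. Write $z$ as a word in $\Sigma_I$, and follow $(x,i)$ along this word. The elements $\delta_J(\lambda)$ commute with $G_I$, and the total displacement is trivial because the action is free. So \eqref{e:transport} shows that $z$ normalizes $E(e,i)$ for all $e$ contained in some neighbourhood of $x$. It acts trivially on this perfect group modulo its centre, hence it acts trivially. By compactness and additivity, $z$ centralizes $\one(A_{J\cup\{i\}})$ for every $i\in I$. Thus it centralizes $\one(A)$. It also centralizes $G_J$, so it is central.

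Hence $K$ is central. The exact sequence $H_2(\Gamma)\to K\to H_1(G)$ shows that $K$ is finitely generated. So $\Gamma=G/K$ is finitely presented.
\end{proof}

\section{Examples}

\subsection{Actions of $\Z^d$}\label{ss:Zd}

Let $\Z^d$ act freely and minimally on a Cantor set $X$. Then $X_m$ is again such a system. The first generator acts by $(x,i)\mapsto(x,i+1)$ for $i<m$ and by $(x,m)\mapsto(e_1x,1)$, and the others act diagonally. Its groupoid is $\cG\times\mathcal R_m$. Free minimal Cantor $\Z^d$-systems have comparison (see \cite[\S6]{Mat12} and \cite{DZ}). So comparison holds in the sense of \S\ref{s:regions}.

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose that $\Gamma(X_m)$ is finitely generated for some $m\geq2$. The translates of the finitely many clopen sets needed to describe the generators generate a Boolean algebra. It suffices to describe all elements of $\Gamma(X_m)$, including the exchange of two layers over an arbitrary clopen set. So it contains all clopen sets, and $X$ is a subshift. By Theorem~\ref{A}, it remains to show that (D$_{d+1}$) fails.

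Assume that it holds. Use the maximum metric, and triangulate $\R^d$ periodically with vertex set $\Z^d$ and simplices of diameter at most $1$. Fix $\lambda\in\Z^d\setminus\{0\}$, and put $D_x=D(\{x,\lambda x\})$. There are scales $1=r_0\leq\dotsb\leq r_{d+1}$, independent of $\lambda$, and for each $j$-simplex $\xi$ of the triangulation a $(j+1)$-chain $h_x(\xi)$ in $\Rips_{r_{j+1}}\Z^d$, such that
$$
\xi-h_x(\partial\xi)-\partial h_x(\xi)\quad\text{is a chain in }\Rips_{r_{j+1}}D_x.
$$
Indeed, by induction $\xi-h_x(\partial\xi)$ is a relative cycle at scale $r_j$, so \eqref{e:D} applies. A filling which works for $x$ works for all nearby points. We can therefore choose $h_x(\xi)$ locally constant in $x$ and equivariant in $(x,\xi)$. By compactness, it is then supported at bounded distance from $\xi$.

It follows that $h_x$ extends to locally finite chains. So the fundamental cycle of $\R^d$ is homologous, in $\Rips_{r_{d+1}}\Z^d$, to a locally finite cycle in $\Rips_{r_{d+1}}D_x$. Map the Rips complex to $\R^d$, affinely on simplices. We find that the fundamental class of $\R^d$ in locally finite homology is carried by the closed $r_{d+1}$-neighbourhood of $D_x$. This neighbourhood must be all of $\R^d$. But by minimality, we can choose $\lambda\neq0$ such that $x$ and $\lambda x$ agree on the ball of radius $r_{d+1}+1$. This is a contradiction.
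\end{proof}

\subsection{Polytope exchanges}\label{ss:poly}

Let $d\geq2$, let $\alpha$ be irrational, and put $\cO=\Z+\Z\alpha$. We consider two finite sets $\Phi$ of linear forms on $\R^d$.
\begin{itemize}
\item In the \emph{rational case}, $\Phi$ consists of the forms $x_i$ and $x_i-x_j$ for $i<j$.
\item In the \emph{golden case}, $\alpha=\tau=(1+\sqrt5)/2$. In addition to the forms above, $\Phi$ contains $x_i+\beta x_j$ for all $i\neq j$. Here $\beta$ is a large power of $\tau$, specified in \S\ref{ss:golden}.
\end{itemize}
A \emph{wall} is a hyperplane $\{\ell=c\}$ with $\ell\in\Phi$ and $c\in\cO$. A \emph{polytope} is a bounded Boolean combination of half-spaces bounded by walls, taken modulo null sets. Let $\widehat V$ be the Stone space of the polytopes. A point of $\widehat V$ lies over a point of $\R^d$ and on a definite side of every wall, and distinct points are separated by a wall. The group $\Lambda=\cO^d/\Z^d\cong\Z^d$ acts by translations on the Cantor set $X=\widehat V/\Z^d$. The action is free, since it factors onto a free action on $\T^d$. It is minimal, since every non-empty clopen set contains the preimage of a non-empty open subset of $\T^d$. Planar models of this kind appear in \cite{CJN,OAI}.

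Fix a real number $\alpha'\neq\alpha$, which in the golden case is the Galois conjugate of $\tau$. Put $(p+q\alpha)'=p+q\alpha'$. The map $c\mapsto(c,c')$ embeds $\cO$ as a lattice in $\R^2$. Each $\ell\in\Phi$ has a conjugate form $\ell'$ with $\ell(t)'=\ell'(t')$ for $t\in\cO^d$. So each wall $H=\{\ell=c\}$ has a \emph{conjugate hyperplane} $H'=\{\ell'=c'\}$. Every form has a coefficient equal to $1$. Hence $\ell(\cO^d)=\cO$, and $\cO^d\cap\ker\ell$ is a lattice in $\ker\ell\times\ker\ell'$ with dense image in $\ker\ell$.

\begin{proposition}\label{p:polyD}
In both cases, $X$ is a subshift which satisfies (D$_d$).
\end{proposition}

\begin{proof}
Choose a partition $\cP$ of $\T^d$ into convex polytopes of diameter less than $1/4$, with a facet parallel to $\ker\ell$ for each $\ell\in\Phi$. We also regard $\cP$ as a periodic tiling of $\R^d$. There are a small $\rho>0$ and, for each $\ell$, a point $p_\ell$ on a wall $H_\ell$ parallel to $\ker\ell$, such that $\cP$ cuts the ball of radius $2\rho$ around $p_\ell$ exactly along $H_\ell$. We code $X$ by $\cP$, so that $\lambda\in D(C)$ if and only if $\cP+\lambda$ separates two points of $C$. Identify $\Lambda$ with a lattice in $\R^d$ by sending the class of $\alpha b$ to $(\alpha'-\alpha)b$ for $b\in\Z^d$. If $t\in\cO^d$ is bounded, then its class lies at bounded distance from $t'$.

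Let $C\subseteq X$ be finite with $\#C\geq2$. All bounds below are independent of $C$.

Suppose first that the image of $C$ in $\T^d$ has diameter at least $\rho$. No non-zero translation of $\T^d$ preserves a member of $\cP$. So for any $p\neq q$ in $\T^d$, some translate of that member by an element of $\Lambda$ contains $p$ in its interior and does not contain $q$ in its closure. The set of pairs at distance at least $\rho$ is compact and invariant. Hence $D(C)$ is coarsely dense in $\R^d$, with a uniform constant.

Now suppose that the diameter is less than $\rho$. Lift $C$ to a subset of $\widehat V$ of the same diameter near the unit cube. Let $\mathcal H$ be the union of the conjugates of all walls which separate two points of $C$. These conjugates form a non-empty locally finite family. We claim that $D(C)$ lies at bounded Hausdorff distance from $\mathcal H$.

If $t$ is bounded and $\cP+t$ separates two points of $C$, then so does a wall $H_0+t$, with $H_0$ from a fixed finite list. The point $t'$ lies at bounded distance from its conjugate $H_0'+t'$. Conversely, let a wall $H$ parallel to $\ker\ell$ separate two points of $C$, and let $v\in H'$. Some point $p\in H$ is within distance $\rho$ of all points of $C$. The vectors $t\in\cO^d$ with $H_\ell+t=H$ form a coset of $\cO^d\cap\ker\ell$. By cocompactness and density, one of them has $p_\ell+t$ within distance $\rho$ of $p$, and $t'$ at bounded distance from $v$. Then $\cP+t$ separates two points of $C$. This proves the claim. In particular, $D(C)$ is never empty, so the coding is injective.

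Let $N_R(\mathcal H)$ be the open Euclidean $R$-neighbourhood of $\mathcal H$. If all points of $C$ lie over the same point of $\R^d$, then the separating walls have a common point. So do their conjugates, because conjugation preserves the solvability of the corresponding linear system. Thus $N_R(\mathcal H)$ is star-shaped.

Otherwise, two points of $C$ lie over distinct points $p,q\in\R^d$. Say $p_i\neq q_i$. For each $j\neq i$, one of $x_j$ and $x_i-x_j$ takes different values at $p$ and $q$. So the rational forms with this property span the dual space. For each of them, the conjugates of the separating walls occur arbitrarily far out in both directions. Hence all components of $\R^d\setminus\mathcal H$ are bounded. The complement of $N_R(\mathcal H)$ is then a locally finite disjoint union of compact convex sets. By Alexander duality, $\tilde H_j(N_R(\mathcal H))=0$ for $j\leq d-2$.

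Finally, the nerve of the cover by $R$-balls around the points of $D(C)$ is naturally homotopy equivalent to $N_R(D(C))$, and these nerves are interleaved with the Rips complexes. So for a suitable $r'$ depending only on $r$, the inclusion $\Rips_rD(C)\to\Rips_{r'}D(C)$ factors up to homotopy through $\R^d$ or through some $N_R(\mathcal H)$.
\end{proof}

The next lemma is familiar from the theory of cut and project patterns (compare \cite{GHK}). Its proof uses the relations between Heaviside functions from \cite{VG}.

\begin{lemma}\label{l:polyH}
In both cases, (H$_n$) holds for all $n$.
\end{lemma}

\begin{proof}
Consider the ring generated by the indicator functions $h_\nu$ of the half-spaces $\{\ell_\nu>c_\nu\}$ bounded by walls. Suppose that $\sum a_\nu\ell_\nu=0$, with all $a_\nu\neq0$. Then $\sum a_\nu(\ell_\nu-c_\nu)$ is constant, so some choice of sides has empty intersection. This gives a relation $\prod h_\nu^\pm=0$, where $h^+=h$ and $h^-=1-h$. It expresses $\prod h_\nu$ in terms of shorter products. So the ring is additively spanned by products $h_1\dotsm h_s$ with linearly independent forms.

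These products fall into finitely many orbits under $\cO^d$, since $(\ell_1,\dotsc,\ell_s)(\cO^d)$ has finite index in $\cO^s$. So the ring is a finitely generated module over the Noetherian ring $\Z[\cO^d]$. The submodule of functions with bounded support is then finitely generated, and it maps onto $C(X,\Z)$. Thus $C(X,\Z)$ is finitely generated over $\Z\Lambda$, and all groups $H_j(\Lambda,C(X,\Z))$ are finitely generated. Now apply Theorem~\ref{t:Li}.
\end{proof}

Since $\Gamma(X_m)/\Gamma'(X_m)$ is finitely generated, finiteness properties of $\Gamma'(X_m)$ pass to $\Gamma(X_m)$. Theorems~\ref{A} and \ref{B} therefore give the following.

\begin{corollary}\label{c:poly}
In both cases and for all large $m$, the group $\Gamma(X_m)$ and its simple commutator subgroup are of type $\FP_d$ but not of type $\FP_{d+1}$.
\end{corollary}

\subsection{The rational case}\label{ss:rational}

\begin{proof}[Proof of Corollary~\ref{D}]
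Consider the rational case with $m$ large. We show that $\Gamma(X_m)$ is not finitely presented. Then neither is $\Gamma'(X_m)$.

For real $\gamma$, let $\mathcal H_k(\gamma)$ be the arrangement of the hyperplanes $\ell=p+q\gamma$, where $\ell\in\Phi$, $p,q\in\Z$ and $|q|\leq k$. Label its chambers by their sign vectors. With $x_0=0$, a sign vector amounts to a system of strict inequalities for the differences $x_i-x_j$. Its solvability is decided by the sums of the bounds along cycles, and so by the signs of numbers $p+q\gamma$ with $|q|\leq(d+1)k$. Hence $\mathcal H_k(\gamma)$ and $\mathcal H_k(\alpha)$ have the same sign vectors when $\gamma$ is close to $\alpha$. The pattern of a point of $X$ on a given ball in $\Z^d$ is a function of its sign vector for a suitable $k$. Apply the same coding rule to the orbit of a generic point under $\gamma\Z^d$, with $\gamma$ rational. We obtain a finite subshift $X'$ all of whose patterns on that ball occur in $X$.

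Suppose that $\Gamma(X_m)$ is finitely presented, with a $3$-cycle of layers among the generators. Each generator is given by a local rule, and each relation can be checked on patterns of bounded size. If the ball is large, these rules define an action on the finite set $X'\times[m]$. The $3$-cycle acts non-trivially. This is impossible, as it lies in the infinite simple group $\Gamma'(X_m)$.

For amenability, take $d=2$ and $\alpha=\tau$. It is proved in \cite[\S4]{OAI} that, for a suitable power $\eta$ of $\tau$, the following group is amenable: the group of piecewise translations of $m$ unit squares by vectors in $\Z[\tau]^2$, where the pieces are bounded by level lines of $x$, $y$, $y-\eta x$ and $x-\eta y$ at levels in $\Z[\tau]$. The map $(x,y)\mapsto(\eta^{-1}x,y)$ preserves $\Z[\tau]^2$ and carries our walls to such lines. So it conjugates $\Gamma(X_m)$ into that group.
\end{proof}

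\subsection{The golden case}\label{ss:golden}

The \emph{index} of $c=p+k\tau\in\cO$ is $k=(c-c')/\sqrt5$. It depends only on the image of $c$ in $\T$, which we call a \emph{cut}. As $\tau$ is badly approximable, there is $\kappa\geq1$ such that any $N\geq2$ consecutive indices give cuts with gaps between $1/(\kappa N)$ and $\kappa/N$. We fix a power $\beta\geq10\kappa^2$ of $\tau$. It is a unit, and $|\beta'|=1/\beta$.

\begin{proposition}\label{p:L}
In the golden case, condition (L) holds for every $m\geq18$.
\end{proposition}

\begin{proof}
An \emph{arc} in direction $j$ is a subset of $X$ given by $x_j\in[a,b)$ for cuts $a,b$. A \emph{box} is an intersection of arcs, one in each direction. For $t\in\cO^d$ and small $r\in\cO$, let $Q_r(t)$ be the cube with centre $t$ and side length $2r$. We identify small subsets of $\R^d$ with their images in the torus, and use the maximum norm.

\emph{Step 1. The initial relations.} Fix positive numbers $\rho,\rho_+,\rho_-,\theta\in\cO$ with $8\rho<1$, $\rho_\pm<\rho$ and $2(\beta+1)\theta<\rho$, such that $\rho_+$ has positive index and $\rho_-$ has negative index. A box is \emph{standard at $t$} if, for each $l$, the endpoints of its $l$-th side lie in
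$$
t_l+\{0,\pm2\theta,\pm\rho_+,\pm\rho_-,\pm\rho,\pm3\rho\}.
$$
Call the forms other than the coordinates \emph{slanted}. For each slanted form $\ell$, choose a $\Z$-basis of $\cO^d\cap\ker\ell$ whose lengths add up to less than $\rho/2$. This is possible after multiplying any basis by a small unit. Let $N_0$ be large in terms of these choices.

Let (Arc$_N$) be the following statement. For each direction and each interval of $N$ consecutive indices, the Boolean algebra generated by the corresponding arcs has an additive system of lifts $U\mapsto\widehat U$ with $\widehat X=\one$. The lift $\widehat U$ depends only on $U$, the map $U\mapsto\widehat U$ is $\Lambda$-equivariant, and lifts in different directions are compatible.

We choose $\mathcal A_0$ to contain the arcs with indices in $[1,N_0]$ and the sets $Q_{4\rho}(0)\cap\{\ell>0\}$. By Lemma~\ref{l:calc}(v), we can arrange (Arc$_{N_0}$). Indeed, it suffices to impose three finite families of relations on the arcs with indices in $[1,N_0]$: invariance under generators of the translations in the other directions, equivariance under the shift of indices by one, and compatibility between directions. Under (Arc$_N$), a box whose sides have lifts has a lift $\widehat Q$, namely their meet.

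For slanted $\ell$, let $s_\ell(0)$ be a lift of $Q_{4\rho}(0)\cap\{\ell>0\}$, and let $s_\ell(t)$ be its translate by $t$. Apply Lemma~\ref{l:calc}(v) to the standard boxes at $0$ and to the lifts $s_\ell(0)$ and $s_\ell(\pm u)$, where $u$ runs through the chosen basis. By equivariance, the following holds for all $t\in\cO^d$.
\begin{enumerate}
\item[(a)] $s_\ell(t)$ is compatible with the standard boxes at $t$. It lies above those contained in $\{\ell>\ell(t)\}$ and is orthogonal to those contained in $\{\ell<\ell(t)\}$.
\item[(b)] $s_\ell(t\pm u)\wedge\widehat Q_{3\rho}(t)=s_\ell(t)\wedge\widehat Q_{3\rho}(t)$.
\end{enumerate}

\emph{Step 2. Sliding along a wall.} Assume (Arc$_N$) with $N\geq N_0$. Let $U,U'$ be arcs in the same direction which have lifts. Suppose that $U'$ contains the $\rho/2$-neighbourhood of $U$, and that their four indices are within distance $4N$ of each other. Then $\widehat U\leq\widehat{U'}$. To see this, join the indices of $U$ to those of $U'$ by a bounded number of intervals of $N$ indices, with consecutive ones sharing at least $N/3$ indices. Enlarge $U$ step by step so that its endpoints have indices in these overlaps. Each step costs $O(1/N)$ in length, so we stay inside $U'$. Now use transitivity of $\leq$. The same conclusion follows for boxes, one direction at a time.

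We deduce the following \emph{sliding rule}. Let $t_0,t_1\in\cO^d$ satisfy $\ell(t_0)=\ell(t_1)$, and let $Q\subseteq Q_{2\rho}(t_0)\cap Q_{2\rho}(t_1)$ be a box which has a lift. Suppose that, in each direction, the indices of $Q$, $t_0$ and $t_1$ are within distance $2N$ of each other. Then $\widehat Q$ is compatible with $s_\ell(t_0)$ if and only if it is compatible with $s_\ell(t_1)$, and in that case the two meets agree.

Indeed, round the coordinates of the segment from $t_0$ to $t_1$ with respect to the chosen basis. This gives a path with steps $\pm u$ which stays within distance $\rho/2$ of the segment. Its indices stay within bounded distance of the corresponding segment of indices. By the previous observation, $\widehat Q\leq\widehat Q_{3\rho}(t)$ for all $t$ on the path. Apply (b) and Lemma~\ref{l:calc}(iv) at each step.

\emph{Step 3. (Arc$_N$) implies (Arc$_{N+1}$) for $N\geq N_0$.} Fix a direction $j$. The algebras for the index intervals $[0,N-1]$ and $[1,N]$ are obtained from the algebra for $[1,N-1]$ by adding one cut each. If the two new cuts lie in different gaps, the two systems of lifts combine by Lemma~\ref{l:calc}(i). Otherwise they lie in one gap $[a,b)$, say at $a<c<c+\epsilon<b$. It suffices to prove
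\begin{equation}\label{e:gap}
\widehat{[a,c)}\perp\widehat{[c+\epsilon,b)}.
\end{equation}
For then the lift of $[c,c+\epsilon)$ can be defined by subtraction, and we pass to other intervals of indices by translation. The new lifts are obtained from old ones by sums and complements, so the other requirements are inherited.

The index of $\epsilon$ is $\pm N$, and $1/(2\kappa N)\leq\epsilon\leq2\kappa/N$. Hence $\beta\epsilon\geq5\kappa/N$. Since $|\epsilon'|\leq\sqrt5N+1$ and $|\beta'|\leq1/10$, the index of $\beta\epsilon$ has absolute value at most $N/8$. Cut all directions other than $j$ at the indices in $[0,N/2]$. The resulting gaps have length at most $3\kappa/N<\beta\epsilon$. Let $E$ be a product of such gaps, and put
$$
E_+=E\times[c+\epsilon,b),\qquad E_-=E\times[a,c).
$$
By Lemma~\ref{l:calc}(iii), it suffices to show that $\widehat E_+\perp\widehat E_-$.

Choose $i\neq j$, and put $\ell=x_i+\beta x_j$. Let $t_+$ be the lower corner of $E_+$, and let $t_-=t_++\beta\epsilon\,e_i-\epsilon\,e_j$. Then $\ell(t_+)=\ell(t_-)$. The box $E_+$ lies in a standard box at $t_+$ on which $x_i\geq t_{+,i}$ and $x_j\geq t_{+,j}$. The box $E_-$ lies in a standard box at $t_-$ on which $x_i\leq t_{-,i}$ and $x_j\leq t_{-,j}$.

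We can choose these standard boxes so that, in each direction, the two arcs being compared belong to a common interval of $N$ indices. In the directions other than $j$, this follows from the bounds $N/2$ and $N/8$. In direction $j$, take the side length to be $\rho_+$ or $\rho_-$, whichever puts the second endpoint into the required interval. So (Arc$_N$) and (a) give
$$
\widehat E_+\leq s_\ell(t_+),\qquad\widehat E_-\perp s_\ell(t_-).
$$
By the sliding rule, $\widehat E_+\leq s_\ell(t_-)$. Lemma~\ref{l:calc}(i) now gives $\widehat E_+\perp\widehat E_-$, which proves \eqref{e:gap}.

Thus the Boolean algebra generated by all boxes has an equivariant additive system of lifts, and the sliding rule holds with no restriction on indices.

\emph{Step 4. $s_\ell(t)$ is compatible with every box in $Q_{2\theta}(t)$.} By Lemma~\ref{l:calc}(ii), it suffices to treat $Q=Q_{2\theta}(t)\cap\{x_l>c\}$ with $|c-t_l|<2\theta$. The two non-zero coefficients of $\ell$ are units. So there is $t_1\in\cO^d$ with $\ell(t_1)=\ell(t)$, $t_{1,l}=c$ and $|t_1-t|\leq2\beta\theta$. The box $Q'=Q_\rho(t_1)\cap\{x_l>c\}$ is standard at $t_1$. By (a) and the sliding rule, it is compatible with $s_\ell(t)$. So is $Q_{2\theta}(t)$, by (a), and hence so is $Q=Q'\cap Q_{2\theta}(t)$.

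For a wall $H$ with slanted form $\ell$, and a box $Q\subseteq Q_{2\theta}(t)$ with $t\in H\cap\cO^d$, put $[H]_Q=s_\ell(t)\wedge\widehat Q$. By the sliding rule, this does not depend on $t$. For a coordinate wall $H$, let $[H]_Q$ be the lift of the part of $Q$ on the positive side of $H$. All these lifts are compatible with all boxes.

\emph{Step 5. Walls through a point.} Consider a family of walls through a common point $p$, and let $\Psi:\R^d\to\R^s$ be given by their forms. The group $\Psi(\cO^d)$ has finite index in $\cO^s\cap\Psi(\R^d)$, and there are only finitely many possibilities for $\Psi$. So there are finitely many such families up to translation by $\cO^d$. For each representative, choose a common point of its walls and a box $Q_0$ with that point in its interior, so small that all $[H]_{Q_0}$ are defined. Apply Lemma~\ref{l:calc}(v) to these finitely many lifts and boxes. This is the last time we increase $L$.

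Since $\cO^d\cap\ker\Psi$ is dense in $\ker\Psi$, we can translate any family through $p$ to its representative in such a way that $p$ lands in the interior of $Q_0$. The same choices of sides occur near $p$ as in $Q_0$. Hence, for all small boxes $Q$ with $p$ in their interior, the lifts $[H]_Q$ of the family are pairwise compatible. Inside $\widehat Q$, they satisfy all Boolean relations which hold between the underlying sets.

Now let $H$ be a wall not containing $p$, with slanted form $\ell$, and suppose that $|p-t|\leq\theta$ for some $t\in H\cap\cO^d$. We claim that $[H]_Q$ equals $\widehat Q$ or $0$ for all small $Q$ around $p$, according to the side of $H$ on which $p$ lies. Say $\ell(p)>\ell(t)$; the other case is symmetric. Let $w\in\{\pm1\}^d$ have the signs of the non-zero coefficients of $\ell$. Then $p-\zeta w\in H$ for some $0<\zeta\leq\theta$. Choose $t_1\in H\cap\cO^d$ close to that point. Then $p$ lies in the interior of a standard box at $t_1$ contained in $\{\ell>\ell(t_1)\}$. So $\widehat Q\leq s_\ell(t_1)$ by (a), and the sliding rule gives the claim. For coordinate walls, the claim is clear.

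\emph{Step 6. Conclusion.} Consider the $\Lambda$-invariant family consisting of the lifts of boxes and the lifts $s_\ell(t)\wedge\widehat Q_\theta(t)$. The underlying sets generate the Boolean algebra of all clopen subsets of $X$. By Step 4, every member is compatible with all boxes.

Take finitely many members and a point $p\in\T^d$. For a small box $Q$ around $p$, their meets with $\widehat Q$ are zero or are meets of lifts $[H]_Q$ and their complements in $\widehat Q$. By Step 5, these meets are pairwise compatible and satisfy every Boolean relation which holds between the underlying sets. This remains true for smaller boxes. By compactness, there is a partition of $X$ into boxes on which it holds. By Lemma~\ref{l:calc}(iii), the chosen members themselves are pairwise compatible, and summing over the partition shows that they satisfy all these relations. So the family extends to an equivariant additive map $U\mapsto\widehat U$ on all clopen sets.
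\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Consider the golden case, and let $m$ be large. By Lemma~\ref{l:polyH}, Proposition~\ref{p:L} and Theorem~\ref{t:fp}, the group $\Gamma(X_m)$ is finitely presented. By Corollary~\ref{c:poly}, it is therefore of type $\F_d$ but not of type $\FP_{d+1}$. The same holds for the infinite simple group $\Gamma'(X_m)$, by Proposition~\ref{p:derived} and Corollary~\ref{c:poly}. Finally, as explained in \S\ref{ss:Zd}, $\Gamma(X_m)$ is the topological full group of the free minimal $\Z^d$-subshift $X_m$.
\end{proof}

\end{document}
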